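\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\newt}{Newt}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
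\numberwithin{equation}{section}

\title[Infinitely many monotone Lagrangian tori in Fano manifolds]{Infinitely many monotone Lagrangian tori in Fano manifolds with a toric degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chanda, Hirschi and Wang found infinitely many pairwise non-symplectomorphic monotone Lagrangian tori in $\bP^n$. We prove that such tori exist in every Fano manifold of complex dimension at least two that has a toric degeneration. This includes all toric Fano manifolds, Fano threefolds, Fano complete intersections in projective space and flag varieties. The main step is to show that one toric degeneration gives rise to infinitely many.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{0.5em}

\section{Introduction}

Let $X$ be a Fano manifold, equipped with a K\"ahler form $\omega$ in the class $c_1(X)$. By Moser's argument, $(X,\omega)$ depends only on the deformation class of $X$. A Lagrangian $L\subset X$ is \emph{monotone} if the area of each class in $\pi_2(X,L)$ is half its Maslov index. We call two Lagrangians \emph{equivalent} if a symplectomorphism of $X$ takes one to the other, and we ask when $X$ contains infinitely many inequivalent monotone tori.

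Vianna showed that this happens for $\bP^2$ \cite{Via16} and for del Pezzo surfaces \cite{Via17}. Chanda, Hirschi and Wang \cite{CHW} lifted his tori to $\bP^n$ and distinguished the lifts using the wall-crossing formula of \cite{PT20}. Diogo, Tonkonog, Vianna and Wu \cite[Theorem B]{DTVW} use Biran's circle bundle construction to treat $\bP^n$, quadrics, cubics, $(\bP^1)^n$ and the flag threefold. Cho, Kim, Kim and Park \cite{CKKP} treat full flag manifolds of all but a few types, using toric degenerations that come from a cluster structure. These constructions start from an infinite family in real dimension four or from a cluster algebra.

We start from a single toric degeneration. By this we mean a $\mathbb{Q}$-Gorenstein degeneration, of some member of the deformation class of $X$, to a normal toric Fano variety $X_P$; see \S\ref{subsec:limits}. Here $P$ is the convex hull of the primitive ray generators of the fan, and $X_P$ need not be Gorenstein. Such a degeneration yields a monotone torus whose disk potential has Newton polytope $P$. We show that $P$ can always be mutated, in a direction lying in any prescribed half-space, so that the result is again a toric degeneration of $X$. For a suitable half-space the mutation strictly decreases a numerical invariant of $P$, so repeating the process never returns to an earlier polytope.

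\begin{Theorem}\label{thm:main}
Let $X$ be a Fano manifold of complex dimension $n\geq 2$ with a toric degeneration $X_{P_0}$. Then there are polytopes $P_1,P_2,\dots$, each a mutation of the previous one, such that
\begin{enumerate}[\normalfont i)]
\item every $X_{P_i}$ is a toric degeneration of $X$;
\item $P_i$ is the Newton polytope of the disk potential of a monotone Lagrangian torus $L_i\subset X$;
\item no two of the $P_i$ are related by $\GL(n,\Z)$.
\end{enumerate}
In particular, the tori $L_i$ are pairwise inequivalent.
\end{Theorem}

\begin{cor}\label{cor:examples}
In complex dimension at least two, each of the following contains infinitely many inequivalent monotone Lagrangian tori:
\begin{enumerate}[\normalfont a)]
\item every toric Fano manifold, that is, every closed monotone toric manifold;
\item every spherical Fano manifold, in particular every full or partial flag variety;
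\item every smooth Fano complete intersection in projective space;
\item every smooth Fano threefold.
\end{enumerate}
\end{cor}

The same methods enlarge the list of tori in projective space itself.

\begin{Theorem}\label{thm:proj}
For $n\geq 3$, $\bP^n$ contains infinitely many inequivalent monotone Lagrangian tori which are equivalent neither to a lifted Vianna torus of \cite{CHW} nor to the monotone Biran lift of a torus in a smooth hypersurface.
\end{Theorem}

\begin{remark}
Theorem \ref{thm:main} fails for $\bP^1$, which has one monotone circle up to equivalence. For $n\geq 4$ we do not remove the hypothesis that a toric degeneration exists. We do not know whether every Fano manifold has one, or whether every Fano manifold contains even one monotone torus.
\end{remark}

\begin{remark}
The passage from a toric degeneration to a torus and its Newton polytope is not new; versions appear in \cite{NNU10,GM,BGM,CKKP}. We include a proof in the generality we need. The link between mutations and varieties with a torus action of complexity one is due to Ilten \cite{Ilt12}. The new ingredients are Proposition \ref{prop:exist} and its combination with Lemma \ref{lem:descent}.
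\end{remark}

\section{Geometric Preliminaries}

In this section we describe the degenerations of $X$ in terms of Hilbert schemes, and we attach a monotone torus to each toric degeneration.

\subsection{Toric degenerations}\label{subsec:limits}

Let $N\cong\Z^n$ and $M$ be dual lattices, and let $T=N\otimes\C^*$, with characters $\chi^m$ for $m\in M$. A \emph{Fano polytope} is a lattice polytope $P\subset N_\R$ with primitive vertices and with $0$ in its interior. Its polar is
$$\Delta_P:=\{u\in M_\R : \pair{u}{v}\geq -1 \text{ for all } v\in P\}.$$
The fan over the faces of $P$ defines a toric variety $X_P$, and every normal toric variety whose anticanonical divisor is $\mathbb{Q}$-Cartier and ample has this form. On a normal variety, a section of $-kK$ means a section over the smooth locus. If $\Omega_0$ is the standard invariant volume form on $T$, then $H^0(X_P,-kK)$ has the basis $\chi^m\Omega_0^{-k}$ with $m\in k\Delta_P\cap M$.

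\begin{defn}\label{def:limit}
A normal projective variety $Y$ is a \emph{limit} of $X$ if there are a flat projective family $\cX\to B$ over a smooth pointed curve $(B,0)$, a relatively ample line bundle $\cL$ and an integer $r>0$ such that
\begin{itemize}
\item $\cX_0\cong Y$;
\item for $t\neq 0$, the fibre $\cX_t$ is a Fano manifold deformation equivalent to $X$, and $\cL|_{\cX_t}\cong\cO(-rK_{\cX_t})$.
\end{itemize}
A \emph{toric degeneration} of $X$ is a limit which is a toric variety.
\end{defn}

Given $r$, put $d+1=h^0(X,-rK_X)$ and $\bP=\bP^d$. Let $Z_r^\circ$ be the open subset of the Hilbert scheme of $\bP$ formed by the Fano manifolds that are deformation equivalent to $X$ and embedded by the complete linear system $|-rK|$. Let $Z_r$ be its closure. Both are invariant under $G:=\GL(d+1,\C)$.

\begin{lemma}\label{lem:hilb}
\begin{enumerate}[\normalfont a)]
\item In Definition \ref{def:limit} we have $\cL\cong\cO(-rK_\cX)$ after shrinking $B$, and $\cL|_Y\cong\cO(-rK_Y)$. In particular, every toric degeneration is of the form $X_P$.
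\item If $Y$ is a limit and $r$ is sufficiently divisible, then every embedding of $Y$ by $|-rK_Y|$ defines a point of $Z_r$.
\item If a point of $Z_r$ is a normal variety $Y$, then $Y$ is a limit and $\cO_Y(1)\cong\cO(-rK_Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The total space $\cX$ is normal. Over $B\setminus\{0\}$, the class $\cL+rK_\cX$ is trivial on the fibres, so it is pulled back from the base. After shrinking $B$ it is therefore a multiple of the prime divisor $\cX_0$, which we may take to be principal. Restricting to the smooth locus of $Y$ gives a). For b), the sections of a high power of $\cL$ commute with base change and embed the family. For c), choose a smooth curve mapping to $Z_r$ through the given point, with general point in $Z_r^\circ$, and apply a).
\end{proof}

\subsection{The torus of a toric degeneration}\label{subsec:torus}

Let $X_P$ be a toric degeneration of $X$. We may assume that $\cX\subset\bP\times B$, that $r\Delta_P$ is a lattice polytope, and that the coordinates $z_m$ of $\bP$, indexed by $m\in r\Delta_P\cap M$, restrict to the monomials on $X_P$. Set $\omega=\frac1r\omega_{\rm FS}$, where $\omega_{\rm FS}$ gives a line area one. Then $\omega$ represents $c_1$ on the smooth fibres.

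The moment map $\frac1r\sum_m |z_m|^2m/|z|^2$ sends the open orbit of $X_P$ onto the interior of $\Delta_P$. Let $\Lambda_0$ be its fibre over $0$. We identify the open orbit with $T$ so that $\Lambda_0$ is the compact torus, and hence $H_1(\Lambda_0;\Z)=N$. Then $z_m=c_m\chi^m$ for nonzero constants with
\begin{equation}\label{eq:centre}
\sum|c_m|^2=1,\qquad \sum|c_m|^2m=0.
\end{equation}
For $\gamma\in N_\R$ put $\|\gamma\|:=\max_{u\in\Delta_P}(-\pair{u}{\gamma})$. This function is subadditive, and $P=\{\|\gamma\|\leq1\}$. The following is the description of disks by Blaschke products from \cite{CO06}, for a singular target.

\begin{lemma}\label{lem:disks}
Let $\varphi\colon(\bD,\partial\bD)\to(X_P,\Lambda_0)$ be holomorphic. Then there are $q\in\Lambda_0$, distinct interior points $a_j\in\bD$ and $\gamma_j\in N\setminus\{0\}$ such that
$$\chi^m\circ\varphi=\chi^m(q)\prod_j b_j^{\pair{m}{\gamma_j}},\qquad b_j(\zeta)=\frac{\zeta-a_j}{1-\bar a_j\zeta}.$$
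The boundary class of $\varphi$ is $\sum\gamma_j$, and its area is $\sum\|\gamma_j\|$.
\end{lemma}

\begin{proof}
Each $\chi^m\circ\varphi$ is meromorphic and has modulus one on $\partial\bD$, and its order at a point is linear in $m$. This gives the formula and the boundary class. The functions
$$z_m=c_m\chi^m(q)\prod_j b_j^{\pair{m}{\gamma_j}+r\|\gamma_j\|}$$
are holomorphic and have no common zero, so they lift $\varphi$ to $\C^{d+1}\setminus\{0\}$. By Stokes' theorem the area is $\frac{1}{2\pi r}\sum_m|c_m|^2\int_{\partial\bD}d\arg z_m$, which is $\sum\|\gamma_j\|$ by \eqref{eq:centre}.
\end{proof}

Call $\varphi$ \emph{basic} if there is only one $\gamma_j$ and it is a vertex $v$ of $P$. Such a disk lies in the smooth chart $\C\times(\C^*)^{n-1}$ given by the ray through $v$. In this chart $\Lambda_0$ is the product torus and the disk is $\bD\times\{\mathrm{pt}\}$. Basic disks are therefore regular, of Maslov index two and of area one. For each $v$, exactly one of them passes through each point of $\Lambda_0$.

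Let $U$ be a relatively compact open subset of the smooth locus of $X_P$ containing all basic disks, and let $t$ be a local coordinate on $B$. The family is a submersion near $U$, so symplectic parallel transport gives symplectic embeddings $\Phi_t\colon U\to\cX_t$ for small $t\geq0$. They depend smoothly on $t$, and $\Phi_0$ is the inclusion. Put $\Lambda_t:=\Phi_t(\Lambda_0)$. Parallel transport identifies the pairs $(\cX_t,\Lambda_t)$ for small $t>0$ with one another. Via a symplectomorphism $\cX_t\cong X$ we obtain a Lagrangian torus $L_P\subset X$.

\begin{lemma}\label{lem:monotone}
The torus $L_P$ is monotone.
\end{lemma}

\begin{proof}
The difference between twice the area and the Maslov index vanishes on $\pi_2(\cX_t)$. As Fano manifolds are simply connected, it descends to a homomorphism on $\pi_1(\Lambda_t)=N$. The images of the basic disks under $\Phi_t$ show that it vanishes on the vertices of $P$, and these span $N_\R$.
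\end{proof}

\section{Mutations of Toric Degenerations}\label{sec:mut}

In this section we produce new toric degenerations from a given one. We use the combinatorial mutations of \cite{ACGK12}, written in terms of the polar polytope.

\begin{defn}\label{def:mut}
Let $w\in M$ be primitive, and let $F\subset w^\perp\subset N_\R$ be a lattice polytope which is not a point. Put
$$\psi_F(u):=\min_{f\in F}\pair{u}{f},\qquad \theta(u):=u-\psi_F(u)\,w.$$
A Fano polytope $P^\dagger$ is the \emph{mutation} of $P$ with \emph{direction} $w$ and \emph{factor} $F$ if $\Delta_{P^\dagger}=\theta(\Delta_P)$.
\end{defn}

Since $\psi_F$ is constant in the direction $w$, the map $\theta$ is a volume-preserving bijection. The goal of the section is the following.

\begin{prop}\label{prop:exist}
Let $n\geq2$, let $X_P$ be a toric degeneration of $X$ and let $\xi\in N_\R$. Then $P$ has a mutation $P^\dagger$, with direction $w$ satisfying $\pair{w}{\xi}\geq0$, such that $X_{P^\dagger}$ is a toric degeneration of $X$.
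\end{prop}

\subsection{Varieties of complexity one}\label{subsec:cone}

We recall some standard facts; compare \cite{PS11,IS17}. Let a torus $T'$ of dimension $n-1$, with character lattice $M'$ and cocharacter lattice $N'$, act faithfully on a normal projective $n$-fold $Y$. The invariant rational functions form the function field of a smooth projective curve $C$. We have $\C(Y)=\C(C)(x_1,\dots,x_{n-1})$ for eigenfunctions $x_i$ whose weights are a basis of $M'$, and we write $x^m$ for the monomial of weight $m$.

For an invariant prime divisor $E\subset Y$, there are $f_E\in N'$, $\mu_E\in\Z_{\geq0}$ and $p\in C$ with
$$\ord_E(gx^m)=\mu_E\ord_p g+\pair{m}{f_E}\qquad\text{for } g\in\C(C).$$
We call $E$ \emph{horizontal} if $\mu_E=0$. Otherwise $E$ \emph{lies over $p$ with multiplicity $\mu_E$}. By invariance, the order of a sum $\sum_m g_mx^m$ is the least order of its terms. Hence $(f_E,\mu_E)$ is primitive, and $\ord_E$ is the valuation of the toroidal divisor over $T'\times C$ with this ray. Logarithmic volume forms have a simple pole along such a divisor. So, for a rational $1$-form $\eta$ on $C$ and $d\log x:=\bigwedge_i d\log x_i$,
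\begin{equation}\label{eq:order}
\ord_E(d\log x\wedge\eta)=\mu_E(\ord_p\eta+1)-1.
\end{equation}
Some divisor lies over each $p\in C$, because a function on $C$ whose only pole is $p$ must have a pole on $Y$. Since $Y$ is birational to $T'\times C$, only finitely many $E$ have $(f_E,\mu_E)\neq(0,1)$, and all but finitely many $p$ have exactly one divisor over them.

We call $(x,y)$ \emph{admissible coordinates} if $C=\bP^1$ with coordinate $y$ and all divisors over points of $\C^*$ have multiplicity one. Suppose this is the case, and put $\Omega=d\log x\wedge d\log y$. By \eqref{eq:order}, $\Omega$ has order $0$ along the divisors over $\C^*$ and order $-1$ along the other invariant divisors. For $u\in M'_\R$ define
$$\phi_p(u)=\min_{E\text{ over }p}\frac{\pair{u}{f_E}+1}{\mu_E}\quad(p=0,\infty),\qquad \phi_p(u)=\min_{E\text{ over }p}\pair{u}{f_E}\quad(p\in\C^*),$$
and let $\Box\subset M'_\R$ be given by $\pair{u}{f_E}\geq-1$ for all horizontal $E$. Then $\sum_{p\in\C^*}\phi_p=\psi_F$ for the lattice polytope
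$$F:=\sum_{p\in\C^*}\Conv\{f_E: E\text{ over }p\}.$$
In $M_\R$, where $M=M'\oplus\Z w$, consider the rational polyhedra
\begin{align*}
\Delta^0&:=\{(u,s): u\in\Box,\ -\phi_0(u)\leq s\leq\phi_\infty(u)+\psi_F(u)\},\\
\Delta^\infty&:=\{(u,s): u\in\Box,\ -\phi_0(u)-\psi_F(u)\leq s\leq\phi_\infty(u)\}.
\end{align*}

The eigensection $g(y)x^m\Omega^{-k}$ of $-kK_Y$ has an invariant divisor. It is therefore regular if and only if $m\in k\Box$ and $\ord_pg\geq-k\phi_p(m/k)$ for all $p\in\bP^1$. For $p\in\C^*$ this bound is the integer $-\phi_p(m)$. It follows that $H^0(Y,-kK_Y)$ has the basis
\begin{equation}\label{eq:basis}
x^my^i\prod_{p\in\C^*}(1-p/y)^{-\phi_p(m)}\,\Omega^{-k},\qquad (m,i)\in k\Delta^\infty\cap M.
\end{equation}
The coefficient of $x^m\Omega^{-k}$ in \eqref{eq:basis} has order $i+\psi_F(m)$ at $y=0$. Hence
\begin{equation}\label{eq:orders}
\{(m,\ord_0g): 0\neq g\,x^m\Omega^{-k}\in H^0(Y,-kK_Y)\}=k\Delta^0\cap M.
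\end{equation}

\begin{lemma}\label{lem:second}
Let $Y$ be a limit of $X$ with admissible coordinates such that $\Delta^0=\Delta_P$. If $F$ is a point, then $Y\cong X_P$. Otherwise $P$ has a mutation $P^\dagger$ with direction $w$ and factor $F$, and $X_{P^\dagger}$ is a toric degeneration of $X$.
\end{lemma}

\begin{proof}
We have $\Delta^\infty=\theta(\Delta_P)$. If $F$ is a point, then $\phi_p$ is linear for every $p\in\C^*$. The sections \eqref{eq:basis} then multiply like monomials and $\theta\in\GL(M)$, so $Y$ and $X_P$ have isomorphic anticanonical rings.

Suppose $F$ is not a point. The bounded set $\Delta^\infty$ is cut out by the inequalities $\pair{\cdot}{v}\geq-1$, where $v$ runs through the vectors
\begin{itemize}
\item $(f_E,0)$ with $E$ horizontal;
\item $(f_E,-\mu_E)$ with $E$ over $\infty$;
\item $(f_E+\mu_Ef,\mu_E)$ with $E$ over $0$ and $f$ a vertex of $F$.
\end{itemize}
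These vectors are primitive, so $\Delta^\infty=\Delta_{P^\dagger}$ for a Fano polytope $P^\dagger$.

Take $r$ sufficiently divisible and embed $Y$ by the sections \eqref{eq:basis} with $k=r$. Multiply the coordinate indexed by $(m,i)$ by $t^i$, and substitute $y/t$ for $y$. This moves $Y$ to the closure $Y_t$ of the image of
$$(x,y)\longmapsto\Big[x^my^i\prod_{p\in\C^*}(1-tp/y)^{-\phi_p(m)}\Big]_{(m,i)\in r\Delta^\infty\cap M}.$$
The flat limit of $Y_t$ as $t\to0$ thus contains $X_{P^\dagger}$ in its monomial embedding. By \eqref{eq:basis} the two schemes have the same Hilbert polynomial, so they are equal. Each $Y_t$ lies in $Z_r$ by Lemma \ref{lem:hilb}b), hence so does $X_{P^\dagger}$. Now apply Lemma \ref{lem:hilb}c).
\end{proof}

\begin{lemma}\label{lem:vertex}
Let $n\geq2$, let $X_P$ be a toric degeneration of $X$, and let $w$ be a vertex of $\Delta_P$ that lies in $M$. Let $Q$ be the facet of $P$ on which $w$ equals $-1$, and let $v_1$ be a vertex of $Q$. Then $P$ has a mutation $P^\dagger$ with direction $w$ and factor $Q-v_1$, and $X_{P^\dagger}$ is a toric degeneration of $X$.
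\end{lemma}

\begin{proof}
As $\pair{w}{v_1}=-1$, the vector $w$ is primitive and $M=M'\oplus\Z w$ with $M'=v_1^\perp\cap M$. Consider $Y=X_P$ with the action of $T'=\ker\chi^w$, and put $x^m=\chi^m$ for $m\in M'$ and $y=\chi^w/(1-\chi^w)$.

The invariant prime divisors are of two kinds. The closures of $\{\chi^w=a\}$, $a\in\C^*$, have $(f_E,\mu_E)=(0,1)$. The toric divisor of a vertex $(f,c)$ of $P$ has $f_E=f$, and $c\geq-1$ because $w\in\Delta_P$. It is horizontal if $c=0$, lies over $y=0$ with multiplicity $c$ if $c>0$, and lies over $y=-1$ with multiplicity one if $c=-1$.

So the coordinates are admissible, $\phi_\infty=1$ and $F=Q-v_1$. The inequalities defining $\Delta^0$ are exactly those defining $\Delta_P$. Since $\dim F=n-1\geq1$, Lemma \ref{lem:second} applies.
\end{proof}

\subsection{Initial forms}\label{subsec:initial}

Embed $X_P\subset\bP$ by the monomials of $r\Delta_P$, and let $T$ act diagonally on $\bP$, extending its action on $X_P$. Let $Y\subset\bP$ be a normal variety with $\cO_Y(1)\cong\cO(-rK_Y)$. We say that $\lambda\in N$ \emph{degenerates $Y$ to $X_P$} if $\lambda(t)^{-1}Y$ converges to $X_P$ in the Hilbert scheme as $t\to0$.

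In this case let $\cY\to\C$ be the resulting flat family. It is trivialised over $\C^*$ by $(z,t)\mapsto\lambda(t)z$. A nonzero rational section $\sigma$ of $-kK_Y$ pulls back to a rational section $\bar\sigma$ of $-kK_{\cY/\C}$. Let $\nu(\sigma)$ be the order of $\bar\sigma$ along the central fibre, and let $\ini(\sigma)$ be the restriction of $t^{-\nu(\sigma)}\bar\sigma$ to $X_P$. The case $k=0$ gives a valuation $\nu$ on $\C(Y)$. We record four properties.
\begin{enumerate}[(I1)]
\item Under products, $\nu$ is additive and $\ini$ is multiplicative.
\item $\ini(\sigma)$ has $\lambda$-weight $\nu(\sigma)$, where $\chi^m\Omega_0^{-k}$ has $\lambda$-weight $\pair{m}{\lambda}$.
\item If $\sigma$ is regular, so is $\ini(\sigma)$. If $k$ is a large multiple of $r$, then $\ini$ identifies the associated graded space of $H^0(Y,-kK_Y)$ with $H^0(X_P,-kK)$.
\item If a subtorus of $T$ preserves $Y$, then it preserves $\nu$ and commutes with $\ini$.
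\end{enumerate}
Properties (I1) and (I4) are immediate. Property (I2) holds because $\bar\sigma$ is invariant under $(z,t)\mapsto(\lambda(a)z,t/a)$. For (I3), note that $\cY\to\C$ is smooth along the smooth locus of $X_P$, and that $t^{-\nu(\sigma)}\bar\sigma$ has no polar divisor. The map from the associated graded space is injective by construction, and both spaces have the dimension given by the Hilbert polynomial.

\begin{lemma}\label{lem:structure}
Let $w\in M$ be primitive and let $\pair{w}{\lambda}=1$. Suppose that $Y$ is invariant under $T'=\ker\chi^w$ and that $\lambda$ degenerates $Y$ to $X_P$. Then $Y$ has admissible coordinates with $\Delta^0=\Delta_P$.
\end{lemma}

\begin{proof}
Write $M=M'\oplus\Z w$ with $M'=\lambda^\perp\cap M$. Let $k$ denote a large multiple of $r$. By (I3) and (I4), every monomial section of $-kK_{X_P}$ is the initial form of a $T'$-eigensection on $Y$. Taking quotients, every character $\chi^{(m,j)}$ is the initial form of an eigenfunction of weight $m$ and valuation $j$. Thus $T'$ acts faithfully, and we can choose the $x_i$ so that $\ini(x^m)=\chi^{(m,0)}$. Moreover $\nu$ maps $\C(C)^*$ onto $\Z$, so it restricts to $\ord_o$ for a point $o\in C$.

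Let $y\in\C(C)$ have a simple zero at $o$, and put $\Omega=d\log x\wedge d\log y$. The function $\ini(y)$ is $T'$-invariant of $\lambda$-weight one, so it is a multiple of $\chi^w$. As a relative form, $\bar\Omega$ equals $d\log\bar x\wedge d\log(t^{-1}\bar y)$, and so it restricts to $\pm\Omega_0$ on the central fibre. Hence, up to a nonzero constant,
\begin{equation}\label{eq:initial}
\ini(g\,x^m\Omega^{-k})=\chi^{(m,\ord_og)}\,\Omega_0^{-k}\qquad\text{for } g\in\C(C)^*.
\end{equation}

Since $0$ is interior to $\Delta_P$, there is a regular section $g\,\Omega^{-k}$ with $\ord_og>0$. Consider the rational section $\tau=g\,(d\log y)^{-k}$ of $-kK_C$. It has order greater than $k$ at $o$. Let $\mu_p$ be the largest multiplicity of a divisor over $p$. By \eqref{eq:order}, regularity of $g\,\Omega^{-k}$ gives $\ord_p\tau\geq k(1-1/\mu_p)$ for every $p$. Taking the degree of $\tau$, we find
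$$2-2\,\mathrm{genus}(C)>1+\sum_{p\neq o}\Big(1-\frac1{\mu_p}\Big).$$
So $C\cong\bP^1$, and at most one $p\neq o$ has $\mu_p>1$.

We may therefore take $y$ to be a global coordinate which vanishes at $o$ and has its pole at this point, if there is one. Then $(x,y)$ is admissible. By \eqref{eq:orders}, \eqref{eq:initial} and (I3), we have $k\Delta^0\cap M=k\Delta_P\cap M$ for all large multiples $k$ of $r$. Thus $\Delta^0=\Delta_P$.
\end{proof}

The next lemma is where the smoothness of $X$ enters the argument of this section.

\begin{lemma}\label{lem:integral}
Suppose that $\lambda$ degenerates a smooth $Y$ to $X_P$, and that $\lambda$ attains its minimum on $\Delta_P$ at a single point $u$. Then $u\in M$.
\end{lemma}

\begin{proof}
The valuation $\nu$ has a centre on the projective variety $Y$. For every large $k$ the line bundle $-kK_Y$ is globally generated, so it has a section $\sigma$ that does not vanish at the generic point of the centre. Any section of $-klK_Y$ is $\sigma^l$ times a function regular at that point. Hence $\sigma^l$ minimises $\nu$ on $H^0(Y,-klK_Y)$. If $l$ is a large multiple of $r$, this minimum is $kl\pair{u}{\lambda}$ by (I2) and (I3).

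Thus $\ini(\sigma)$ is a nonzero section of $-kK_{X_P}$ of $\lambda$-weight $k\pair{u}{\lambda}$. So $k\Delta_P$ contains a lattice point on which $\lambda$ takes this value, and that point can only be $ku$. Using two consecutive values of $k$ gives $u\in M$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exist}}

Take $r$ sufficiently divisible, so that $X_P\subset\bP$ defines a point $z_0\in Z:=Z_r$. Write $Y_z$ for the subscheme given by $z\in Z$. We let $\tau\in T$ act on $Z$ by $Y\mapsto\tau^{-1}Y$. This action fixes $z_0$.

\emph{Step 1: a slice.} We use the construction underlying Luna's slice theorem. Embed $Z$ equivariantly in the projectivisation of a representation $W$ of $G$, and write $z_0=[e]$. Choose a $T$-invariant complement $W'$ of $\C e+\mathfrak{g}e$ in $W$. The set $A=\{[e+e']:e'\in W'\}$ is a vector space with origin $z_0$, on which $T$ acts linearly. Put $\Sigma:=Z\cap A$, a closed $T$-invariant subset of $A$. We claim the following.
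\begin{enumerate}[(S1)]
\item $z_0$ is an isolated point of $\Sigma\cap Gz_0$.
\item Every neighbourhood of $z_0$ in $\Sigma$ meets $Z_r^\circ$.
\item For $z$ in a $G$-invariant neighbourhood of $z_0$ in $Z$, the scheme $Y_z$ is a limit of $X$, embedded by the complete linear system $|-rK|$.
\item $z_0$ is an isolated point of the fixed locus $\Sigma^T$.
\end{enumerate}

The tangent spaces of $A$ and $Gz_0$ at $z_0$ are complementary, which gives (S1). It also shows that $G\times A\to\bP(W)$ is a submersion at $(1,z_0)$. The preimage of $Z$ is $G\times\Sigma$, and $Z_r^\circ$ is dense and invariant, so (S2) follows.

Being normal, lying in no hyperplane and having $h^0(\cO(1))\leq d+1$ are open $G$-invariant conditions. Together with Lemma \ref{lem:hilb}c) this gives (S3). If $z$ is as in (S3) and is $T$-fixed, then $Y_z$ contains a point with no vanishing coordinate. The closure of its orbit is a translate of $X_P$ by a diagonal matrix, and it equals $Y_z$ for dimension reasons. So $z\in Gz_0$, and (S4) follows from (S1).

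\emph{Step 2: a one-parameter subgroup.} Let $\mathcal{W}\subset M_\R$ be the finite set consisting of the nonzero weights of $A$, the vertices of $\Delta_P$, and the differences of distinct vertices of $\Delta_P$. By scaling a generic rational point close to $-\xi$, we find $\lambda\in N$ which vanishes on no element of $\mathcal{W}$ and satisfies
\begin{equation}\label{eq:sign}
\pair{w}{\lambda}<0\ \Longrightarrow\ \pair{w}{\xi}\geq0\qquad\text{for } w\in\mathcal{W}.
\end{equation}
Decompose $A=A_-\oplus A_0\oplus A_+$ by the sign of the $\lambda$-weight. Then $A_0$ is the $T$-fixed subspace. We distinguish two cases.

\emph{Step 3: the case $\Sigma\cap A_-\neq\{z_0\}$.} Take a nonzero point of $\Sigma\cap A_-$. The weights of its nonzero components span a strictly convex cone. Choose an element of $N$ which is nonnegative on this cone and vanishes on it exactly along one extremal ray, and take the limit of the point under the corresponding subgroup. We obtain a nonzero $z\in\Sigma\cap A_-$ whose weights are all positive multiples of one primitive vector $w$. By \eqref{eq:sign}, $\pair{w}{\xi}\geq0$.

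The torus $\ker\chi^w$ fixes $z$. If $\pair{w}{\lambda'}=1$, then $\lambda'(t)\cdot z\to z_0$ as $t\to0$. Thus (S3) applies to $z$, and $\lambda'$ degenerates $Y_z$ to $X_P$. If $Y_z$ were isomorphic to $X_P$, then (S3) would give $z\in Gz_0$. The punctured curve $\lambda'(\C^*)\cdot z$ would then lie in $\Sigma\cap Gz_0$, contradicting (S1). Lemmas \ref{lem:structure} and \ref{lem:second} now give the required mutation, with direction $w$.

\emph{Step 4: the case $\Sigma\cap A_-=\{z_0\}$.} We show that a neighbourhood of $z_0$ in $\Sigma$ lies in $A_+$. Fix a Hermitian norm on $A$ for which the weight spaces are orthogonal. Suppose that points $z_i\in\Sigma$ converge to $z_0$ and have nonzero components $z_i^-\in A_-$. For large $i$ there is $t_i\in(0,1)$ with $|\lambda(t_i)\cdot z_i^-|=1$. The other two components of $\lambda(t_i)\cdot z_i$ tend to zero. So a subsequence converges to a unit vector in $\Sigma\cap A_-$, which is impossible.

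Hence every $z\in\Sigma$ close to $z_0$ lies in $A_0\oplus A_+$. Its component in $A_0$ is $\lim_{t\to0}\lambda(t)\cdot z$. This is a point of $\Sigma^T$ close to $z_0$, so it equals $z_0$ by (S4).

By (S2), $\lambda$ therefore degenerates a smooth variety $Y_z$, with $z\in Z_r^\circ$, to $X_P$. The minimum of $\lambda$ on $\Delta_P$ is negative and is attained at a single vertex $w$. We have $w\in M$ by Lemma \ref{lem:integral}, and $\pair{w}{\xi}\geq0$ by \eqref{eq:sign}. Lemma \ref{lem:vertex} gives the required mutation. \qed

\begin{remark}
In Step 3 we first deform $X_P$ and then degenerate. This cannot be avoided: for a Markov triple with $a,b,c\geq2$, the limit $\bP(a^2,b^2,c^2)$ of $\bP^2$ has no nontrivial degenerations \cite{MZ}.
\end{remark}

\section{Distinguishing the Tori}

As in \cite{Via16,CHW}, we tell tori apart by the Newton polytopes of their disk potentials. We first compute this polytope for $L_P$. Then we show that the mutations of \S\ref{sec:mut} can be chosen so that no polytope recurs.

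\subsection{Newton polytopes}

Let $L$ be a monotone torus with an orientation and a spin structure. Its \emph{disk potential} is $W_L=\sum_{\gamma\in H_1(L;\Z)}n_\gamma x^\gamma$. Here $n_\gamma$ counts the $J$-holomorphic disks of Maslov index two with boundary class $\gamma$ through a generic point of $L$, for a generic compatible $J$. It does not depend on the point or on $J$; see for instance \cite{PT20}. Changing the orientation or the spin structure only changes the signs of the $n_\gamma$. So the \emph{Newton polytope}
$$\newt(W_L):=\Conv\{\gamma:n_\gamma\neq0\}$$
is an invariant of the equivalence class of $L$, up to $\GL(n,\Z)$.

\begin{prop}\label{prop:newton}
If $X_P$ is a toric degeneration of $X$, then $\newt(W_{L_P})=P$, and $n_v=\pm1$ for every vertex $v$ of $P$.
\end{prop}

\begin{proof}
We use the notation of \S\ref{subsec:torus}. For $\gamma\in N\setminus\{0\}$ and $t>0$, let $\mathcal{M}_t(\gamma)$ be the space of disks in $(\cX_t,\Lambda_t)$ with area one, boundary class $\gamma$ and one boundary marked point, which are holomorphic for the complex structure of $\cX_t$. Nonconstant disks and spheres have positive integral area. So disks of area one with nonzero boundary class cannot bubble as $J$ varies. Consequently $n_\gamma=0$ if $\mathcal{M}_t(\gamma)$ is empty, and $n_\gamma$ is the degree of the evaluation map on $\mathcal{M}_t(\gamma)$ if this space is regular.

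Suppose $t_i\to0$ and $\varphi_i\in\mathcal{M}_{t_i}(\gamma)$. Extend $\Phi_t|_{\Lambda_0}$ to a smooth isotopy $g_t$ of $\bP$ with $g_0=\mathrm{id}$. The disks $g_{t_i}^{-1}\circ\varphi_i$ are holomorphic for almost complex structures that converge smoothly to the standard one, and their areas tend to one. Their boundaries lie on $\Lambda_0$, which is contained in the Lagrangian torus $\widehat\Lambda=\{|z_m|=|c_m|\}$ of $\bP$.

By Gromov compactness \cite{Fra08}, a subsequence converges to a stable holomorphic disk of area one. Its image lies in $X_P$ and its boundary lies on $\Lambda_0$. Its boundary class is $\gamma$, because $H_1(\Lambda_0;\Z)\to H_1(\widehat\Lambda;\Z)$ is injective. Applying Lemma \ref{lem:disks} to all its disk components, we obtain $\gamma_j\in N\setminus\{0\}$ with
\begin{equation}\label{eq:area}
\gamma=\sum_j\gamma_j,\qquad 1=\sum_j\|\gamma_j\|+(\text{area of the sphere components}).
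\end{equation}
Thus $\|\gamma\|\leq1$. As $0\in P$, this proves $\newt(W_{L_P})\subset P$.

Now let $\gamma=v$ be a vertex of $P$. Then $\|v\|=1$, so there is no nonconstant sphere component, and \eqref{eq:area} writes $v$ as a convex combination of the points $\gamma_j/\|\gamma_j\|\in P$. Hence every $\gamma_j$ is a positive multiple of $v$. Since $v$ is primitive, there is a single $\gamma_j$ and it equals $v$. The limit is therefore one basic disk, and the convergence is smooth after reparametrisation.

It follows that for small $t$ all elements of $\mathcal{M}_t(v)$ lie in $\Phi_t(U)$, and that $\Phi_t^{-1}$ takes them close to basic disks. The marked basic disks with boundary class $v$ form a compact regular family, which evaluates diffeomorphically onto $\Lambda_0$. The complex structures pulled back by $\Phi_t$ converge to that of $U$. By the implicit function theorem, $\mathcal{M}_t(v)$ is regular and evaluates diffeomorphically onto $\Lambda_t$. So $n_v=\pm1$.
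\end{proof}

\subsection{A decreasing invariant}

For a Fano polytope $P$ and $\xi\in N_\R$, put
$$V_P(\xi):=\int_{\Delta_P}e^{-\pair{u}{\xi}}\,du.$$
This function is strictly convex, and it is proper because $0$ is interior to $\Delta_P$. Let $\xi_P$ be its minimiser and put $V(P):=V_P(\xi_P)$. The number $V(P)$ is invariant under $\GL(n,\Z)$. We borrow $V_P$ from the theory of K\"ahler--Ricci solitons \cite{TZ02,WZ04}, where $\xi_P$ is the soliton vector field of $X_P$, but we need nothing from that theory.

\begin{lemma}\label{lem:descent}
If $P^\dagger$ is a mutation of $P$ with direction $w$ and $\pair{w}{\xi_P}\geq0$, then $V(P^\dagger)<V(P)$.
\end{lemma}

\begin{proof}
Let $F$ be the factor, fix $f\in F$, and put $\delta(u):=\pair{u}{f}-\psi_F(u)$. This function is continuous and nonnegative. It does not vanish identically near $0$, because $F$ is not a point. For $\xi\in N_\R$ set $\xi^\dagger:=\xi+\pair{w}{\xi}f$. From $\pair{w}{f}=0$ we get
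$$\pair{\theta(u)}{\xi^\dagger}=\pair{u}{\xi}+\pair{w}{\xi}\,\delta(u).$$
As $\theta$ preserves volume,
\begin{equation}\label{eq:compare}
V_{P^\dagger}(\xi^\dagger)=\int_{\Delta_P}e^{-\pair{u}{\xi}-\pair{w}{\xi}\delta(u)}\,du.
\end{equation}
If $\pair{w}{\xi_P}>0$, then \eqref{eq:compare} is less than $V(P)$ for $\xi=\xi_P$.

If $\pair{w}{\xi_P}=0$, take $\xi=\xi_P+\epsilon\lambda$ with $\pair{w}{\lambda}=1$. At $\epsilon=0$, the integral \eqref{eq:compare} equals $V(P)$. Since $\xi_P$ is a critical point of $V_P$, its derivative in $\epsilon$ there is $-\int_{\Delta_P}\delta(u)e^{-\pair{u}{\xi_P}}du<0$. So it is less than $V(P)$ for small $\epsilon>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Given the toric degeneration $X_{P_i}$, apply Proposition \ref{prop:exist} with $\xi=\xi_{P_i}$, and let $P_{i+1}$ be the resulting mutation. This gives i) by induction. By Lemma \ref{lem:descent}, $V(P_0)>V(P_1)>\cdots$, which gives iii). The tori $L_i:=L_{P_i}$ satisfy ii) by Lemma \ref{lem:monotone} and Proposition \ref{prop:newton}. Their Newton polytopes are pairwise inequivalent, and hence so are the tori. \qed

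\subsection{Proof of Corollary \ref{cor:examples}}

We need one toric degeneration in each case. A toric Fano manifold is a toric degeneration of itself. Alexeev and Brion \cite{AB04} prove that every polarised projective spherical variety degenerates flatly to a $\mathbb{Q}$-polarised normal toric variety. Applying this to $(X,-K_X)$ gives b).

For c) and d) we use binomial degenerations, as in \cite{ILP13,Pri}. Let $S=\C[z_j]$ be the Cox ring of a projective toric variety. Consider homogeneous binomials
$$\beta_i=\prod_{j\in J_i}z_j-g_i,$$
where the sets $J_i$ are nonempty and disjoint, and each $g_i$ is a nonconstant monomial in the variables outside $\bigcup J_i$. Order the monomials so that the products are the leading terms. These are pairwise coprime, so the $\beta_i$ are a Gr\"obner basis and a regular sequence, and the remaining variables are not zero divisors in $R=S/(\beta_i)$. Inverting these variables gives a Laurent polynomial ring in which every $z_j$ is a monomial. Hence $R$ is an affine semigroup ring.

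The Jacobian of the $\beta_i$ has full rank unless two variables from one $J_i$ vanish. In that case a variable of $g_i$ vanishes too. These three variables and the other binomials again have coprime leading terms, so this happens in codimension at least two in $\operatorname{Spec}R$. By Serre's criterion $R$ is normal. For an ample class $H$, the variety $\Proj\bigoplus_kR_{kH}$ is thus normal and toric. Deforming the $\beta_i$ to general equations of the same degrees gives a flat family. If its general fibre is a Fano manifold on which $H$ restricts to $-K$, we have a toric degeneration.

A Fano complete intersection of degrees $d_i$ in $\bP^l$ has $\sum d_i\leq l$. So we can take disjoint sets $J_i\subset\{1,\dots,l\}$ of size $d_i$ and $g_i=z_0^{d_i}$. This proves c).

There are $105$ deformation families of smooth Fano threefolds; see \cite{CCGK16} for a list with constructions. For each of the $98$ families with very ample anticanonical bundle, Prince \cite[Theorem 1.1 and \S3]{Pri} gives a Gorenstein toric Fano variety that smooths to a member of the family. The other seven are listed below, in Mori--Mukai numbering. The variables $s_i$ are coordinates on $\bP^1$, the $x_i$ have weight one, $y$ has weight two and $z$ has weight three.
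\begin{center}
\begin{tabular}{lll}
Family & Ambient variety & Binomials\\ \hline
sextic double solid & $\bP(1,1,1,1,3)$ & $x_1x_2x_3z-x_0^6$\\
double Veronese cone & $\bP(1,1,1,2,3)$ & $x_2yz-x_0^6$\\
2--1 & $\bP^1\times\bP(1,1,1,2,3)$ & $x_2yz-x_0^6$,\quad $s_1x_1-s_0x_0$\\
2--2 & $\mathbb{F}$ & $s_1x_1x_2y-s_0^2x_0^4$\\
2--3 & $\bP^1\times\bP(1,1,1,1,2)$ & $x_2x_3y-x_0^4$,\quad $s_1x_1-s_0x_0$\\
9--1 & $\bP^1\times\bP(1,1,1,2)$ & $x_1x_2y-x_0^4$\\
10--1 & $\bP^1\times\bP(1,1,2,3)$ & $x_1yz-x_0^6$
\end{tabular}
\end{center}
Here $\mathbb{F}$ is the $\bP(1,1,1,2)$-bundle over $\bP^1$ with $\deg s_i=(1,0)$, $\deg x_i=(0,1)$ and $\deg y=(1,2)$. The class $(1,1)$ is ample on $\mathbb{F}$, and a general hypersurface of degree $(2,4)$ is a double cover of $\bP^1\times\bP^2$ branched in bidegree $(2,4)$. In each row, general equations of the given degrees define a member of the family, and by adjunction $-K$ is the restriction of an ample class. This proves d). \qed

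\subsection{Proof of Theorem \ref{thm:proj}}

There are infinitely many pairs of positive integers with $1+b^2+c^2=3bc$ and $bc>1$. Fix one, and put $(q_1,\dots,q_n)=(b^2,c^2,bc,\dots,bc)$.

The space $\bP(1,q_1,\dots,q_n)$ is a limit of $\bP^n$ by a cone construction (compare \cite{DLT}), which we recall. By \cite{HP10}, the plane $S=\bP(1,b^2,c^2)$ is the central fibre of a $\mathbb{Q}$-Gorenstein family $\pi\colon\mathcal{S}\to B$ with general fibre $\bP^2$. After shrinking $B$, the family is trivial over $B\setminus\{0\}$ by Tsen's theorem. The closure $H$ of a constant family of lines then satisfies $3H\sim-K_{\mathcal{S}}$ near $S$. Since $\mathcal{S}$ is klt, the sheaves $\cO(kH)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM98}. So they restrict to the sheaves $\cO_S(kbc)$, which have no first cohomology. Thus $\bigoplus_k\pi_*\cO(kH)$ is flat and commutes with base change. Adjoining $n-2$ variables of degree one and taking $\Proj$ gives the required family.

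The polytope $P$ of this limit has as vertices a basis $v_1,\dots,v_n$ of $N$ and $v_0=-\sum q_iv_i$. The vector $w\in M$ with $\pair{w}{v_i}=-1$ for all $i\geq1$ is a vertex of $\Delta_P$, and
$$\ell:=\pair{w}{v_0}=\sum q_i=(n+1)bc-1.$$
Lemma \ref{lem:vertex} gives a toric degeneration $X_{P^\dagger}$ with factor $F=\Conv\{v_i-v_1:1\leq i\leq n\}$. Substituting $\theta^{-1}(u)=u+\psi_F(u)w$ into the inequalities for $\Delta_P$ turns them into $\pair{u}{v_1}\geq-1$ and $\pair{u}{v_0}+\ell\psi_F(u)\geq-1$. Hence $P^\dagger$ is the simplex with vertices
$$v_1\qquad\text{and}\qquad v_i':=v_0+\ell(v_i-v_1),\quad 1\leq i\leq n.$$
They satisfy $\ell^2v_1+\sum q_iv_i'=0$. So the barycentric coordinates of the origin are
$$\frac{\ell}{\ell+1}=\frac1{n+1}\cdot\frac{\ell}{bc}\qquad\text{and}\qquad\frac{q_i}{\ell(\ell+1)}=\frac1{n+1}\cdot\frac{q_i}{\ell bc}.$$
The largest of them determines $bc$. By Proposition \ref{prop:newton}, the tori $L_{P^\dagger}$ therefore represent infinitely many equivalence classes.

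By \cite[Theorem 1.1]{CHW}, the Newton polytope of a lifted Vianna torus is a simplex with one triangular face whose edge lengths form a Markov triple, and all its other edges have affine length one. Since $n\geq3$, the simplex $P^\dagger$ has the face $\Conv(v_1',v_2',v_3')$, whose edges all have length $\ell>1$. As $(\ell,\ell,\ell)$ is not a Markov triple, $L_{P^\dagger}$ is not equivalent to a lifted Vianna torus.

Finally, consider the monotone Biran lift of a torus in a smooth hypersurface of degree $k\leq n$. By \cite[Theorem A and (1.4)]{DTVW}, some linear function takes the value $-1$ on one exponent of its potential and the value $k/(n+1-k)$ on all the others. If its Newton polytope is a simplex with $0$ in the interior, one barycentric coordinate of the origin is therefore $k/(n+1)$. For $P^\dagger$ no coordinate has this form, because $\ell/bc=n+1-1/bc$ is not an integer and $0<q_i/(\ell bc)<1$. \qed

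\end{document}
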